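\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RCA}{\mathsf{RCA}}
\newcommand{\ACA}{\mathsf{ACA}}
\newcommand{\RT}{\mathsf{RT}}
\newcommand{\HT}{\mathsf{HT}}
\newcommand{\FS}{\operatorname{FS}}
\newcommand{\FIN}{\mathrm{FIN}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\halt}{\operatorname{time}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\later}{\mathrm{later}}
\newcommand{\never}{\mathrm{never}}
\newcommand{\seq}[1]{\langle #1\rangle}
\newcommand{\fr}[1]{[\![#1]\!]}
\newcommand{\cred}{\leq_{\mathrm c}}
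\newcommand{\ncred}{\nleq_{\mathrm c}}
\newcommand{\Tred}{\leq_{\mathrm T}}

\begin{document}

\title{The effective content of bounded sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The principle $\HT^{\leq n}_k$ says that every $k$-coloring of the positive integers has an infinite set whose sums of at most $n$ distinct elements all receive one color. We show that no level of the arithmetical hierarchy suffices to solve its computable instances, even for $n=3$. For each $m$ there is a computable finite coloring such that every solution $H$ for sums of at most three terms satisfies $\emptyset^{(m)}\Tred H''$. Over $\RCA_0$, the three-term principle for all finite colorings implies Ramsey's theorem for all exponents, so it is not provable in $\ACA_0$. For two colors, by contrast, we prove an arithmetical upper bound that does not depend on the length of the sums. There is a constant $C$ such that, for every $n$, each computable instance of $\HT^{\leq n}_2$ has a solution computable from $\emptyset^{(C)}$.
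\end{abstract}

\maketitle

\section{Introduction}

Since the work of Jockusch \cite{Jockusch}, the strength of a partition theorem has been measured by comparing it with Ramsey's theorem. The comparison can be made by provability over $\RCA_0$, or by reductions between problems. Astor, Dzhafarov, Solomon, and Suggs \cite{ADSS} used reductions to study consequences of Ramsey's theorem for pairs, and found that apparently minor choices in the formulation of a principle can change its computational content. Here we study two such choices in Hindman's theorem \cite{Hindman}: the number of colors and the number of terms in a sum. General references are Simpson \cite{Simpson} and Hirschfeldt \cite{Hirschfeldt}.

Blass, Hirst, and Simpson \cite{BHS} proved that Hindman's theorem implies $\ACA_0$ and follows from $\ACA_0^+$, the system asserting that $\omega$-jumps exist. Blass \cite{Blass} proposed studying its restrictions to sums of bounded length, expecting the complexity to grow with the bound. Sums of \emph{exactly} $n$ terms can be handled by Ramsey's theorem for $n$-tuples. Sums of \emph{at most} $n$ terms are much harder: Hindman, Leader, and Strauss \cite[Question 12]{HLS} asked whether even the case $n=2$ has a proof that does not give the full theorem.

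Dzhafarov, Jockusch, Solomon, and Westrick \cite{DJSW} showed that sums of at most three terms can code $\emptyset'$, and Carlucci, Ko{\l}odziejczyk, Lepore, and Zdanowski \cite{CKLZ} did the same for two terms. For the unrestricted theorem, Liao \cite{Liao} found a computable instance with no $\Pi^0_3$ solution, and Liu and Patey \cite{LP} showed that a solution can avoid computing any given non-arithmetical set. These results leave the bounded principles anywhere between one jump and $\omega$ jumps.

We improve both bounds. Three terms already force arbitrarily many jumps as the number of colors grows. Consequently, no proof of the three-term principle can be carried out with Ramsey's theorem for a fixed exponent, and the same is true a fortiori of Hindman's theorem. With two colors, on the other hand, one fixed number of jumps suffices for every bound on the length. So for two colors, increasing the length does not push solutions up through the arithmetical hierarchy.

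Section \ref{sec:bkg} gives the definitions and states the results. Section \ref{sec:many} proves the lower bound by an elementary construction. Section \ref{sec:two} proves the upper bound using the structure theory of minimal dynamical systems. These two sections are independent.

\section{Background}\label{sec:bkg}

Let $\N=\omega\setminus\{0\}$. For $H\subseteq\N$, let $\FS(H)$ be the set of non-empty finite sums of distinct elements of $H$, and let $\FS^{\leq n}(H)$ be the set of those with at most $n$ terms.

\medskip
\noindent\textbf{Hindman's theorem for bounded sums ($\HT^{\leq n}_k$).} For every $c:\N\to k$ there is an infinite $H\subseteq\N$ such that $c$ is constant on $\FS^{\leq n}(H)$.
\medskip

We call $c$ an \emph{instance} and $H$ a \emph{solution}, and write $\HT^{\leq n}$ for $\forall k\,\HT^{\leq n}_k$. As in \cite{ADSS}, $\mathsf P\cred\mathsf Q$ means that each $\mathsf P$-instance $X$ computes a $\mathsf Q$-instance all of whose solutions, joined with $X$, compute solutions to $X$.

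The system $\ACA_0'$ adds to $\RCA_0$ the statement that $Z^{(m)}$ exists for all $m$ and $Z$. It is equivalent to full Ramsey's theorem, $\forall m\,\forall k\,\RT^m_k$, and is strictly stronger than $\ACA_0$ (see \cite[Chapter 6]{Hirschfeldt}).

Let $\FIN$ be the set of non-empty finite subsets of $\omega$, and write $v<t$ if $\max v<\min t$. A \emph{block sequence} is an infinite sequence $h_0<h_1<\cdots$ in $\FIN$. It is \emph{$3$-homogeneous} for a coloring of $\FIN$ if all unions of one, two, or three of its terms have the same color. The following translation is known (see \cite{DJSW,CKLZ}).

\begin{proposition}\label{prop:apart}
Every $f:\FIN\to k$ computes an instance of $\HT^{\leq3}_{2k}$ each of whose solutions computes a $3$-homogeneous block sequence for $f$.
\end{proposition}

\begin{proof}
Let $s(a)$ be the set of positions of the non-zero ternary digits of $a$. Color $a$ by its lowest non-zero ternary digit together with $f(s(a))$. If two elements $a,b$ of a solution had $\min s(a)=\min s(b)$, then $a+b$ would have a different lowest non-zero digit. So we can computably thin the solution until the sets $s(a)$ form a block sequence. On the thinned set, $s$ takes sums to unions.
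\end{proof}

Here are our main results.

\begin{theorem}\label{thm:lower}
For every $m$ and $Z$ there is a $Z$-computable instance of $\HT^{\leq3}$, with $2\cdot640^m$ colors, such that $Z^{(m)}\Tred(Z\oplus H)''$ for every solution $H$.
\end{theorem}

\begin{theorem}\label{thm:reversal}
$\RCA_0+\HT^{\leq3}$ proves $\ACA_0'$. Hence $\ACA_0$ does not prove $\HT^{\leq3}$.
\end{theorem}

\begin{theorem}\label{thm:upper}
There is a constant $C$ with the following property. For every $A\subseteq\N$ and $n\geq1$ there is an infinite $H\Tred A^{(C)}$ such that $\FS^{\leq n}(H)\subseteq A$ or $\FS(H)\cap A=\emptyset$.
\end{theorem}

\begin{corollary}\
\begin{enumerate}
\item For every $m$ there is a $k$ such that some computable instance of $\HT^{\leq3}_k$ has no $\emptyset^{(m)}$-computable solution. For this $k$, we have $\HT^{\leq3}_k\ncred\RT^m_l$ for all $l$.
\item $\HT^{\leq n}_2\cred\RT^{C+2}_2$ for all $n$.
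\item There is a single $k$ such that $\HT^{\leq3}_k\ncred\HT^{\leq n}_2$ for all $n$.
\end{enumerate}
\end{corollary}

\begin{proof}
For part 1, apply Theorem \ref{thm:lower} with $m+3$, and recall that computable instances of $\RT^m_l$ have $\Pi^0_m$ solutions \cite{Jockusch}. Also by \cite{Jockusch}, each $A$ computes an instance of $\RT^{C+2}_2$ whose solutions, joined with $A$, compute $A^{(C)}$. So part 2 follows from Theorem \ref{thm:upper}. Part 3 follows from that theorem and part 1 with $m=C$.
\end{proof}

These results are not a complete classification. We do not prove the converse of Theorem \ref{thm:reversal}, our lower bound needs three terms, and our upper bound covers only two colors. We also make no claim that the proof of Theorem \ref{thm:upper} can be formalized in $\ACA_0$.

\section{Many colors}\label{sec:many}

We prove Theorems \ref{thm:lower} and \ref{thm:reversal}. The starting point is the device of summing a quantity over the gaps of a finite set, used in \cite{BHS,Carlucci,CKLZ}. Suppose $B(v\cup t)=B(v)+B(t)-g(\max v)$ for $v<t$, and $B$ is constant on blocks and their unions. Then the constant is the limit of $g$ along the blocks, so $B$ reveals a jump.

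To repeat this, the next $g$ must consult that jump. It can only guess the jump from the part of the set above the gap, and then appending $t$ disturbs the guesses at all the gaps inside $v$. We design guesses for which these disturbances have a small sum. The design depends on an integer parameter, and we cannot tell in advance which parameter gives correct guesses. However, every parameter will give a limiting guess at \emph{some} set, and this lets one finite coloring control all parameters at once.

\subsection{Preliminaries}

Let $\halt^X(e)\in\omega\cup\{\infty\}$ be the halting time of $\Phi^X_e(e)$. A computation halting in $s$ steps queries only $X\res s$. Put
\[
W(X)=\{\seq{e,s}:(\exists e'\leq e)\ s\leq\halt^X(e')<\infty\},\qquad J(X)=X\oplus W(X).
\]
Then $J(X)\equiv_{\mathrm T}X'$ uniformly: to decide whether $e\in X'$, find $s$ with $\seq{e,s}\notin W(X)$ and run the computation for $s$ steps.

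\begin{definition}
A \emph{record of length $j$} is a map
\[
r:\{0,\ldots,j-1\}\to\{0,\ldots,j-1\}\cup\{\later,\never\}.
\]
Let $R_j$ be the set of these records.
\begin{enumerate}
\item For $i\leq j$, the record $r|i$ is obtained by restricting $r$ to arguments below $i$ and replacing numerical values $\geq i$ by $\later$.
\item The \emph{true record} $r^X_j$ sends $e$ to $\halt^X(e)$ if this is less than $j$, to $\never$ if it is $\infty$, and to $\later$ otherwise.
\item For $\sigma\in2^\ell$, the record $r_\sigma\in R_\ell$ sends $e$ to its halting time with oracle $\sigma$ if this is less than $\ell$, and to $\never$ otherwise.
\item For $r,r'\in R_j$ and $i\leq j$, we write $r\equiv_i r'$ if $r(e)=r'(e)$ whenever $e<i$ or one of $r(e),r'(e)$ is a number.
\item A record $r$ \emph{confirms} $\seq{e,s}$ if $r(e')$ is a number $\geq s$ for some $e'\leq e$.
\end{enumerate}
\end{definition}

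Write $[r]$ for the basis vector of $\Q^{R_j}$ indexed by $r$, and extend $[r]\mapsto[r|i]$ linearly to a map $x\mapsto x|i$. For $x\in\Q^{R_j}$ and $i\leq j$, put
\[
|x|=\sum_r|x(r)|,\qquad \|x\|=\sum_r\dist(x(r),5\Z),\qquad
\|x\|_i=\sum_E\dist\Big(\sum_{r\in E}x(r),5\Z\Big),
\]
where $E$ ranges over the $\equiv_i$-classes. All three satisfy the triangle inequality, and none increases under a restriction for which it remains defined. We have $\|x\|_i\leq\|x\|_{i'}\leq\|x\|\leq|x|$ for $i\leq i'\leq j$. Since $\|[r]-[r']\|_i=2$ when $r\not\equiv_i r'$,
\begin{equation}\label{eq:unique}
\text{if $\|x-[r]\|_i<\tfrac12$ and $\|x-[r']\|_i<\tfrac12$, then $r\equiv_i r'$.}
\end{equation}

For a rational vector $\alpha\in[0,1]^\ell$, let $\lambda(\alpha)$ be the expectation of $[r_\sigma]$, where the bits $\sigma(y)$ are independent and equal $1$ with probability $\alpha(y)$. Changing one coordinate at a time gives
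\begin{equation}\label{eq:lip}
|\lambda(\alpha)-\lambda(\alpha')|\leq2\ell\,|\alpha-\alpha'|_\infty.
\end{equation}
Set $\eta_0=1$, and for $\ell\geq1$ set $\eta_\ell=\eta_{\ell-1}/(100\ell^2)$ and $\delta_\ell=\eta_\ell/(4\ell)$. For $b\geq1$,
\begin{equation}\label{eq:sum}
\sum_{\ell\geq b}4\ell\eta_\ell\leq\frac{\eta_{b-1}}{20b}.
\end{equation}

Fix $Z$ for the rest of the section, and write $v_{>\ell}=\{z\in v:z>\ell\}$.

\begin{definition}\label{def:guess}
By recursion on $\kappa\in\omega^{<\omega}$ we define, for each $v\in\FIN$, a \emph{guess} $a^\kappa_\ell(v)\in[0,1]^\ell$ for $\ell<\min v$ and a \emph{tally} $B^\kappa_j(v)\in\Q^{R_j}$ for $j\leq\min v$. Start with $a^\emptyset_\ell(v)=Z\res\ell$. Given $a^\kappa$, put
\[
B^\kappa_j(v)=-\sum_{\ell\in v,\ \ell<\max v}\lambda\big(a^\kappa_\ell(v_{>\ell})\big)|j.
\]
For $i,y\in\omega$ and $\ell\geq1$, let $d^{\kappa i}_\ell(v,y)$ be the minimum of $1/2$ and all the numbers
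\[
\|B^\kappa_j(v)-[r]\|_i+\delta_\ell\|B^\kappa_j(v)-[r]\|,
\]
where $i\leq j\leq\min v$ and $r\in R_j$ confirms $y$. The coordinates below $\ell$ of the next guess are
\[
a^{\kappa i}_\ell(v)(2y)=a^\kappa_\ell(v)(y),\qquad
a^{\kappa i}_\ell(v)(2y+1)=\min\big\{1,\ \ell\big(\tfrac12-d^{\kappa i}_\ell(v,y)\big)\big\}.
\]
\end{definition}

All these quantities are rational and uniformly primitive recursive in $Z$. Note that $B^\kappa_j(v)|j'=B^\kappa_{j'}(v)$ for $j'\leq j$, and that $d^{\kappa i}_\ell(v,y)$ is non-increasing in $\ell$.

Suppose we are given sets $Z_\mu$ for the initial segments $\mu\preceq\kappa$. We say $t$ is \emph{$\kappa$-accurate at $\ell$} if $\ell<\min t$ and
\[
|a^\mu_\ell(t)-Z_\mu\res\ell|_\infty\leq2\eta_\ell\ \text{ for }\mu\preceq\kappa,\qquad
\|B^\mu_\ell(t)-[r^{Z_\mu}_\ell]\|\leq\eta_\ell\ \text{ for }\mu\prec\kappa.
\]
The next lemma says that appending an accurate set barely changes a guess. It assumes no accuracy of $v$.

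\begin{lemma}\label{lem:append}
Given $\kappa$ and sets $Z_\mu$ as above, there is an $L\geq1$ such that the following holds. Suppose $b=\min v\geq L$ and $t$ is $\kappa$-accurate at $\max v$. Then for all $\mu\preceq\kappa$:
\begin{enumerate}
\item $|a^\mu_\ell(v\cup t)-a^\mu_\ell(v)|_\infty\leq\eta_\ell$ for $\ell<b$;
\item $\big|B^\mu_j(v\cup t)-B^\mu_j(v)-B^\mu_j(t)+[r_{Z_\mu\res\max v}|j]\big|\leq\eta_{b-1}/(20b)$ for $j\leq b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $L$ above every finite value $\halt^{Z_\mu}(e)$ with $\mu i\preceq\kappa$ and $e<i$. We use induction on $\mu$, for all $v,t$ simultaneously. Part 1 is trivial for $\mu=\emptyset$.

Assume part 1 for $\mu$, and write $X=Z_\mu$. The vector $B^\mu_j(v\cup t)-B^\mu_j(v)-B^\mu_j(t)$ equals
\[
-\lambda(a^\mu_{\max v}(t))|j-\sum_{\ell\in v,\ \ell<\max v}\Big(\lambda(a^\mu_\ell(v_{>\ell}\cup t))-\lambda(a^\mu_\ell(v_{>\ell}))\Big)|j.
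\]
Apply accuracy to the first term and part 1 to each pair $v_{>\ell},t$. Then \eqref{eq:lip} and \eqref{eq:sum} give part 2.

Now suppose $\mu i\preceq\kappa$, $i\leq j\leq b$, and $1\leq\ell<b$. By part 2 and accuracy, the vector $D=B^\mu_j(v\cup t)-B^\mu_j(v)$ satisfies
\[
\big\|D-[r^X_j]+[r_{X\res\max v}|j]\big\|\leq\frac{\eta_{b-1}}{20b}+\eta_b\leq\delta_\ell.
\]
The two records here differ only at arguments $e$ with $\max v\leq\halt^X(e)<\infty$, where one says $\later$ and the other $\never$. Any such $e$ is at least $i$, so the records are $\equiv_i$-equivalent. Hence $\|D\|_i\leq\delta_\ell$ and $\|D\|\leq3$.

Since $v$ and $v\cup t$ have the same minimum, the minima defining $d^{\mu i}_\ell(v,y)$ and $d^{\mu i}_\ell(v\cup t,y)$ range over the same pairs $(j,r)$. They therefore differ by at most $4\delta_\ell$. So the odd coordinates of the guess change by at most $4\ell\delta_\ell=\eta_\ell$. The even coordinates are covered by part 1 for $\mu$. This proves part 1 for $\mu i$.
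\end{proof}

The use of three terms is confined to the following lemma.

\begin{lemma}\label{lem:color}
There is a primitive recursive coloring $\chi$ of the non-empty finite sequences of rationals with $640$ colors that has the following property. Let $b_u\in\{0,1\}$ and $\xi_u\in\mathbb R$ for $u\in\omega$. For $p=1,2,3$, let $x^{p,k}$, $k\in\omega$, be finite rational sequences with lengths tending to infinity, such that for each $u$,
\[
\lim_k x^{p,k}_u=b_u+p\xi_u\quad\text{in }\mathbb R/10\Z.
\]
If all the $x^{p,k}$ have the same color, then $\xi_u\in5\Z$ for all $u$.
\end{lemma}

\begin{proof}
Write $\fr\theta=\dist(\theta,\Z)$. Let $\rho(x)=\max_u8^{-u}\fr{x_u}$, and let $u(x)$ be the least index attaining the maximum. The color of $x$ has three components. The first two are
\[
\chi_1(x)=\lfloor2\log_2\rho(x)\rfloor\bmod4,\qquad \chi_2(x)=\lfloor20x_{u(x)}\rfloor\bmod40,
\]
both taken to be $0$ if $\rho(x)=0$. The third, $\chi_3(x)$, is the first of the residues $\lfloor x_u+1/2\rfloor\bmod5$ that lies in $\{2,3,4\}$, or $0$ if there is none.

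Let $\rho_p=\max_u8^{-u}\fr{p\xi_u}$, so that $\rho(x^{p,k})\to\rho_p$. We have $\rho_2\leq2\rho_1$, $\rho_3\leq3\rho_1$, and $\rho_1\leq\rho_2+\rho_3$. Suppose $\rho_1>0$. Whenever $\rho_p>0$, the indices $u(x^{p,k})$ are bounded, so after passing to a subsequence they have a constant value $u_p$. Then $\rho_p=8^{-u_p}\fr{p\xi_{u_p}}$. Put $\theta=\xi_{u_1}$.

If $\fr\theta\leq1/4$, then $\rho_2=2\rho_1$. For large $k$, the integer parts defining $\chi_1(x^{1,k})$ and $\chi_1(x^{2,k})$ then differ by $1$, $2$, or $3$, a contradiction. So $\fr\theta>1/4$.

Choose $p\in\{2,3\}$ with $1/2\leq\rho_p/\rho_1\leq3$. Since $\chi_2$ is constant, $b_{u_p}+p\xi_{u_p}$ and $b_{u_1}+\theta$ are within $1/20$ modulo $2$. Hence $\fr{p\xi_{u_p}}\geq1/5$, and $\fr{p\xi_{u_p}}/\fr\theta\in[2/5,2]$. If $u_p<u_1$ then $\rho_p/\rho_1\geq16/5$, and if $u_p>u_1$ then $\rho_p/\rho_1\leq1/4$. So $u_p=u_1$, and $(p-1)\theta$ is within $1/20$ of $2\Z$. This gives $\fr\theta\leq1/20$, again a contradiction.

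Thus every $\xi_u$ is an integer. Suppose $u$ is least with $\xi_u\notin5\Z$. Modulo $5$, the three numbers $b_u+p\xi_u$ are distinct and differ from $b_u$. So two of them lie in $\{2,3,4\}$. For large $k$, these are the values of $\chi_3$ on the corresponding $x^{p,k}$, a contradiction.
\end{proof}

\subsection{Proofs of the theorems}

For each $q$, effectively list all triples $(\kappa_u,j_u,r_u)$ with $\kappa_u\in\omega^q$ and $r_u\in R_{j_u}$, allowing repetitions, so that $j_u\leq u$. Define
\[
f_q(t)=\chi\big(\seq{B^{\kappa_u}_{j_u}(t)(r_u):u\leq\min t}\big).
\]
Call a block sequence $(h_k)$ \emph{convergent} if each $d^{\kappa i}_\ell(h_k,y)$ converges in $\mathbb R$, and each coordinate of each $B^\kappa_j(h_k)$ converges in $\mathbb R/10\Z$. The guesses then converge as well. By compactness, every block sequence has a convergent subsequence.

Fix a convergent block sequence, and denote the limits by $\bar d$, $\bar B$, and $\bar a$. Let
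\[
Z_\kappa=\{y:\bar a^\kappa_\ell(y)=1\text{ for all large }\ell\}.
\]
We say $\kappa$ is \emph{exact} if $\bar a^\kappa_\ell=Z_\kappa\res\ell$ for all large $\ell$. It is \emph{sound} if it is exact and $\bar B^\kappa_j\equiv[r^{Z_\kappa}_j]\pmod5$ for all $j$. The empty string is exact, with $Z_\emptyset=Z$.

\begin{lemma}\label{lem:children}
If $\kappa$ is sound, then $\kappa i$ is exact for every $i$, and $Z_{\kappa i}=J(Z_\kappa)$ for some $i$.
\end{lemma}

\begin{proof}
Write $X=Z_\kappa$ and $B=B^\kappa$. For large $\ell$, the even coordinates of $\bar a^{\kappa i}_\ell$ give $X$. If $y\in W(X)$, then $r^X_j$ confirms $y$ for large $j$, so $\bar d^{\kappa i}_\ell(y)=0$ for all $\ell\geq1$.

Call $y$ \emph{false for $i$} if $y\notin W(X)$ and $\bar d^{\kappa i}_{\ell_0}(y)<1/2$ for some $\ell_0$. If nothing is false for $i$, then $\kappa i$ is exact and $Z_{\kappa i}=J(X)$.

\smallskip
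\noindent\emph{Claim.} Let $y=\seq{e,s}$ be false for $i$, as witnessed by $\ell_0$, and fix $N$. For all large $k$, the minimum $d^{\kappa i}_{\ell_0}(h_k,y)<1/2$ is attained at a pair $(j,r)$ such that $r|i=r^X_i$ and, for some $e'\leq e$, the value $r(e')$ is a number $\geq N$ while $\halt^X(e')=\infty$.
\smallskip

We may assume $N$ exceeds $i$, $e$, and all finite $\halt^X(e')$ with $e'\leq e$. Take $k$ so large that the minimum is below $1/2$ and $\|B_N(h_k)-[r^X_N]\|<1/2$. Let $(j,r)$ attain the minimum, and put $j'=\min\{j,N\}$. By \eqref{eq:unique}, $r|j'\equiv_i r^X_{j'}$, so $r|i=r^X_i$.

Choose $e'\leq e$ such that $r(e')$ is a number $\geq s$. Then $e'<j'$. If $r(e')<j'$, then $\halt^X(e')=r(e')$ and $y\in W(X)$, which is not the case. So $j'\leq r(e')<j$, whence $j'=N$. Moreover, $r^X_N(e')$ is not a number, so $\halt^X(e')=\infty$ by the choice of $N$. This proves the claim.

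Suppose something is false for $i$. Choose a false $y=\seq{e,s}$ with $e$ least, and write $\bar d^{\kappa i}_{\ell_0}(y)=1/2-\gamma$ with $\gamma>0$. The records in the claim confirm every $\seq{e^*,s^*}$ with $e^*\geq e$ and $s^*\leq N$. As $N$ is arbitrary,
\[
\bar d^{\kappa i}_\ell(\seq{e^*,s^*})\leq\tfrac12-\gamma\qquad(\ell\geq\ell_0,\ e^*\geq e,\ s^*\in\omega).
\]
So for $\ell\geq\max\{2,\ell_0,1/\gamma\}$, the odd coordinates of $\bar a^{\kappa i}_\ell$ agree with the characteristic function of $W(X)\cup\{\seq{e^*,s^*}:e^*\geq e\}$. Thus $\kappa i$ is exact in this case too.

Finally, suppose that something is false for every $i$. Choose $i_0<i_1<\cdots$ and pairs $\seq{e_p,s_p}$ false for $i_p$, with $e_p<i_{p+1}$. Let $\ell_0$ witness the falsity of the first pair, and fix an integer $P>2+2/\delta_{\ell_0}$. Applying the claim with one large $k$, we obtain $j_p$, $r_p$, and $e'_p\leq e_p$ for all $p<P$ such that
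\[
\|B_{j_p}(h_k)-[r_p]\|_{i_p}<\tfrac12,\qquad r_p(e'_p)\text{ is a number},\qquad r_p(e'_{p'})=\never\ \text{ for }p'<p.
\]
We also have $\|B_{j_0}(h_k)\|\leq1+1/\delta_{\ell_0}<P/2$.

If $p>0$ and $j_p\geq j_0$, then \eqref{eq:unique} gives $r_p|j_0\equiv_{i_0}r_0$, which fails at $e'_0$. So $j_p\leq j_0$ for all $p<P$, and we may define
\[
E_p=\{r\in R_{j_0}:r|j_p\equiv_{i_p}r_p\}.
\]
For $p'<p$, members of $E_{p'}$ have a number at $e'_{p'}$, while members of $E_p$ have $\never$ there. Hence these sets are pairwise disjoint. The sum of the coordinates of $B_{j_0}(h_k)$ over each $E_p$ is within $1/2$ of $1$ modulo $5$. Therefore $\|B_{j_0}(h_k)\|\geq P/2$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:level}
Suppose all strings of length less than $q$ are sound, and $(h_k)$ is $3$-homogeneous for $f_q$. Then all strings of length $q$ are sound.
\end{lemma}

\begin{proof}
All strings of length at most $q$ are exact, by Lemma \ref{lem:children}. For such $\kappa$, put $\xi^\kappa_j=\bar B^\kappa_j-[r^{Z_\kappa}_j]$. For $p=1,2,3$ we construct sets $t^p_k$, each a union of $p$ blocks of which the first is $h_k$, such that whenever $|\kappa|\leq q$:
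\begin{enumerate}
\item[(a)] $\limsup_k|a^\kappa_\ell(t^p_k)-Z_\kappa\res\ell|_\infty\leq\eta_\ell$ for all large $\ell$;
\item[(b)] $B^\kappa_j(t^p_k)\to[r^{Z_\kappa}_j]+p\xi^\kappa_j$ modulo $10$, for all $j$.
\end{enumerate}

Take $t^1_k=h_k$. Suppose (a) and (b) hold for $p$. We have $\xi^\mu_j\equiv0\pmod5$ when $|\mu|<q$. So for each $\kappa$ with $|\kappa|\leq q$ and each sufficiently large $\ell$, the set $t^p_{k'}$ is $\kappa$-accurate at $\ell$ for all large $k'$.

Given $k$, consider the finitely many $\kappa$ of length at most $q$, with entries below $k$, for which $t^p_{k'}$ is $\kappa$-accurate at $\max h_k$ for all large $k'$. Choose one $k'>k$ that works for all of them, and let $t^{p+1}_k=h_k\cup t^p_{k'}$.

For each fixed $\kappa$, Lemma \ref{lem:append} applies to this union for all large $k$. Its first part gives (a), since $\kappa$ is exact. Its second part gives (b), since the error tends to $0$ and $r_{Z_\kappa\res\max h_k}|j=r^{Z_\kappa}_j$ for large $k$.

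All the $t^p_k$ have the same color under $f_q$. By (b) and Lemma \ref{lem:color}, $\xi^\kappa_j\equiv0\pmod5$ for all $\kappa$ of length $q$ and all $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Apply Proposition \ref{prop:apart} to the product of $f_0,\ldots,f_{m-1}$. A solution $H$ computes a block sequence that is $3$-homogeneous for each of these colorings. Successive bisection, using questions about whether a $(Z\oplus H)$-computable set is infinite, gives a convergent subsequence whose limits are uniformly computable from $(Z\oplus H)''$.

By induction and Lemma \ref{lem:level}, all strings of length less than $m$ are sound for this subsequence. Lemma \ref{lem:children} then gives an exact $\kappa$ of length $m$ with $Z_{\kappa\res(q+1)}=J(Z_{\kappa\res q})$ for all $q<m$. Thus $Z_\kappa\equiv_{\mathrm T}Z^{(m)}$. Since $\bar a^\kappa_\ell=Z_\kappa\res\ell$ for all large $\ell$, we have $Z_\kappa\Tred(Z\oplus H)''$.
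\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reversal}]
By \cite{DJSW}, we may work in $\ACA_0$. Fix $m$ and $Z$. The colorings $f_q$ are uniformly primitive recursive in $Z$, so $\HT^{\leq3}$ provides the block sequence used above.

Sequential compactness of compact metric spaces is provable in $\ACA_0$ \cite[Section III.2]{Simpson}. It gives a convergent subsequence together with the family of its limits. The family $\seq{Z_\kappa:\kappa\in\omega^{<\omega}}$ and the predicates ``exact'' and ``sound'' are arithmetical in these data. The proofs of the lemmas use only arithmetical comprehension, induction, and bounding, and so do the two inductions on length in the preceding proof.

We obtain a sequence $X_0,\ldots,X_m$ with $X_0=Z$ and $X_{q+1}=J(X_q)$. Since $X'$ is uniformly computable from $J(X)$, this sequence computes $Z,Z',\ldots,Z^{(m)}$.
\end{proof}

\section{Two colors}\label{sec:two}

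We prove Theorem \ref{thm:upper}. The recursive step in Lemma \ref{lem:step} is a topological counterpart of the progressive measures of Kra, Moreira, Richter, and Robertson \cite{KMRR}. The family $\mathcal Q$ in Lemma \ref{lem:avoid} comes from the work of Ellis, Glasner, and Shapiro \cite{EGS}.

\subsection{Preliminaries}

A \emph{system} $(X,T)$ is a compact metric space with a homeomorphism. The semigroup $\beta\N$ acts on it by $py=\lim_{w\to p}T^wy$, with $(p+q)y=p(qy)$. A point is \emph{minimal} if it lies in a minimal subsystem. We use the following standard facts (see \cite{Auslander,HS}), in which $I$ is any minimal left ideal of $\beta\N$.
\begin{itemize}
\item Each $Iy$ is a minimal subsystem. A point is minimal exactly when some idempotent of $I$ fixes it.
\item If $v\in I$ is idempotent, then $v+I$ is a group with identity $v$. For any $q$, the set $I+q$ is a minimal left ideal.
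\item The image of a minimal idempotent under $w\mapsto jw$, for $j\geq1$, is a minimal idempotent.
\item Idempotents act as the identity on distal systems.
\item A factor map between minimal systems takes non-empty open sets to sets with non-empty interior.
\end{itemize}

Let $(X,T)$ be minimal. We have $(y,z)\in\RP^{[d]}$ if for every $\varepsilon>0$ there are $y',z'$ within $\varepsilon$ of $y,z$ and integers $n_1,\ldots,n_d$ such that $T^sy'$ and $T^sz'$ are within $\varepsilon$ for every non-empty subset sum $s$ of the $n_i$. Write $y\sim z$ if this holds for all $d$. This is a closed invariant equivalence relation. The quotient $X_\infty$ is an inverse limit of minimal nilsystems, and in particular is distal \cite{HKM,SY,DDMSY}. Let $\pi_X:X\to X_\infty$ be the quotient map.

We need two further theorems.

\begin{theorem}[Huang, Shao, and Ye \cite{HSY}]\label{thm:hsy}
Let $(X,T)$ be minimal, $(y,z)\in\RP^{[d]}$, and $V$ a neighborhood of $z$. If $O$ is a neighborhood of a point $o$ in a $d$-step nilsystem $(Y,S)$, then $T^sy\in V$ and $S^so\in O$ for some $s\in\Z$.
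\end{theorem}

\begin{theorem}[Glasner, Huang, Shao, Weiss, and Ye \cite{GHSWY}]\label{thm:ghswy}
Let $(Y,S)$ be minimal. There are minimal systems $Y^*$ and $Y^*_\infty$, almost one-to-one factor maps $\sigma:Y^*\to Y$ and $\varsigma:Y^*_\infty\to Y_\infty$, and a factor map $\pi^*:Y^*\to Y^*_\infty$ with $\pi_Y\sigma=\varsigma\pi^*$, such that the following holds. For each $d\geq2$ and all $y$ in a dense $G_\delta$ subset of $Y^*$, the orbit closure of $(y,\ldots,y)$ under $S\times S^2\times\cdots\times S^d$ is a union of fibers of $\pi^*\times\cdots\times\pi^*$.
\end{theorem}

We use them in the following forms.

\begin{lemma}\label{lem:lift}
Let $(M,T)$ and $(Y,S)$ be minimal, and let $\varphi:Y\to M$ be continuous with $\varphi S=T^j\varphi$, where $j\geq1$. If $y\in Y$ and $z\sim\varphi(y)$, then there is a $y'\sim y$ with $\varphi(y')=z$.
\end{lemma}

\begin{proof}
The space $M$ is a finite disjoint union of clopen $T^j$-minimal sets, one of which is $\varphi(Y)$. Any $j$ integers have a non-empty subset sum divisible by $j$. So witnesses for $(\varphi(y),z)\in\RP^{[dj]}$ give witnesses for $\RP^{[d]}$ that are multiples of $j$. It follows that $z\in\varphi(Y)$, and that $\varphi(y)\sim z$ in $(\varphi(Y),T^j)$.

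By Theorem \ref{thm:hsy}, there is a sequence of integers $s$ along which $\varphi(S^sy)\to z$ and $\pi_Y(S^sy)\to\pi_Y(y)$. Let $y'$ be a cluster point of the $S^sy$.
\end{proof}

\begin{lemma}\label{lem:ap}
Let $(Y,S)$ be minimal and $d\geq1$. Suppose $O_0,\ldots,O_d$ are non-empty open sets with $\pi_Y(O_0)\subseteq\pi_Y(O_i)$ for all $i$. Then there are $y\in Y$ and $b\in\Z$ with $S^{ib}y\in O_i$ for all $i\leq d$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:ghswy} with $d+1$. Preimages of dense $G_\delta$ sets under factor maps of minimal systems are dense $G_\delta$. So we can choose $y^*\in\sigma^{-1}(O_0)$ satisfying the conclusion of that theorem, such that $z=\pi_Y\sigma(y^*)$ has only one $\varsigma$-preimage.

Each $\sigma^{-1}(O_i)$ contains a point over $z$, which must then lie in the $\pi^*$-fiber of $y^*$. Hence the orbit closure of $(y^*,\ldots,y^*)$ meets $\prod_i\sigma^{-1}(O_i)$. Choose $b$ with $S^{(i+1)b}\sigma(y^*)\in O_i$ for all $i$, and put $y=S^b\sigma(y^*)$.
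\end{proof}

\subsection{Proof of the theorem}

Fix $A$. Let $T$ be the shift on $2^\Z$, let $x$ be the characteristic function of $A$, and let $U=\{y:y(0)=1\}$. Thus $w\in A$ if and only if $T^wx\in U$.

Call an object \emph{simple} if it is computable from $A^{(c)}$ for a constant $c$ independent of $A$ and $n$. We code a closed set by the set of cylinders that meet it. The non-empty closed sets thereby form a closed subspace of Cantor space, so closed families of them can be coded in the same way.

By compactness, emptiness of an effectively closed set is an arithmetical question. Any non-empty simple closed set has a simple member, for instance its lexicographically greatest one. We will perform only a fixed finite number of arithmetical operations, in which $n$ occurs only as a number parameter. Ultrafilters serve only to show that our searches succeed.

Choose a simple minimal subsystem $M$ of the $\omega$-limit set of $x$. To obtain one, go through the cylinders in order, and forbid all shifts of each one whenever this leaves a non-empty set. The relation $\sim$ on $M$ is simple, directly from its definition.

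\begin{lemma}\label{lem:fiber}
There are a simple $\sim$-class $F\subseteq M$ and a minimal left ideal $I$ such that $vx\in F$ for every idempotent $v\in I$.
\end{lemma}

\begin{proof}
Let $G$ be the closed set of non-principal $q$ such that $qx\in M$ and $qz\sim z$ for all $z\in M$. The non-principal $q$ with $qx\in M$ form a non-empty closed left ideal. Its idempotents belong to $G$, so $G\neq\emptyset$.

A cylinder $V$ meets $Gx$ if and only if the following holds: for all rational $\varepsilon>0$, all $r$, and all $z_1,\ldots,z_r\in M$, there is a $w>1/\varepsilon$ such that $T^wx\in V$, $\dist(T^wx,M)<\varepsilon$, and each $(T^wz_i,z_i)$ has distance less than $\varepsilon$ from $\sim$. For fixed $\varepsilon$ and $r$, this says that a simple sequence of open sets covers $M^r$. Hence $Gx$ is simple.

Choose a simple point $y_0=qx$ with $q\in G$, and let $F$ be its class. Let $I=I_0+q$, where $I_0$ is any minimal left ideal. If $v=p+q\in I$ is idempotent, then $v$ and $q$ act as the identity on $M_\infty$, and so $p$ does too. Thus $vx=py_0\in F$.
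\end{proof}

Fix such $F$ and $I$. For non-empty $D\subseteq M$, let $p\circ D=\lim_{w\to p}T^w\overline D$ in the Hausdorff metric. This is the action of $\beta\N$ on the system of non-empty closed subsets of $M$, and $pD\subseteq p\circ D$. For a minimal idempotent $u$, put $K_u=u\circ(uF)$. Then
\[
uF\subseteq K_u\subseteq F,\qquad u\circ K_u=K_u.
\]

\begin{lemma}\label{lem:avoid}
If $K_u\cap U=\emptyset$ for some minimal idempotent $u$, then $\FS(H)\cap A=\emptyset$ for some simple infinite $H$.
\end{lemma}

\begin{proof}
For any minimal idempotent $u$, the orbit closure $\mathcal Q_u$ of $K_u$ is minimal. We first show that it is simple and independent of $u$.

Let $P_r$ be the closure of the set of minimal points of $(M^r,T\times\cdots\times T)$ whose coordinates are $\sim$-equivalent. A cylinder meets $P_r$ exactly when some tuple with equivalent coordinates visits it with bounded gaps. So the $P_r$ are uniformly simple. Let $\mathcal D$ be the family of non-empty closed $D$ with $D^r\subseteq P_r$ for all $r$. This family is closed, invariant, and simple. It contains $\overline{uF}$, and hence includes $\mathcal Q_u$.

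Conversely, let $\vec z$ be a minimal tuple with equivalent coordinates. Some $p$ sends it into $F^r$. Then $up\vec z\in K_u^r$, and the orbit closure of $up\vec z$ contains $\vec z$. So some member of $\mathcal Q_u$ contains all coordinates of $\vec z$. By compactness, the same holds for each tuple in $P_r$, and every $D\in\mathcal D$ is contained in a member of $\mathcal Q_u$.

The lexicographically greatest member of $\mathcal D$ is simple and maximal under inclusion. It therefore belongs to every $\mathcal Q_u$. So all the $\mathcal Q_u$ equal its orbit closure $\mathcal Q$, which is simple.

By hypothesis, the simple closed family $\{K\in\mathcal Q:K\subseteq F\setminus U\}$ is non-empty. Choose a simple member $K$ and an idempotent $v\in I$ with $v\circ K=K$. We claim that $vx\in K$.

Write $K=p\circ K_v$ with $p\in I$. Replacing $p$ by $v+p$, we may assume that $p$ lies in the group $v+I$. Let $p'$ be its inverse there. Since $K$ and $K_v$ lie in $F$, the element $p$ fixes the point $\pi_M(F)$ of $M_\infty$, and so does $p'$. Hence $p'vx\in vF\subseteq K_v$, and $vx=pp'vx\in K$.

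It follows that each clopen $V\supseteq K$ admits arbitrarily large $w$ with $T^wx\in V$ and $T^wK\subseteq V$. Start with $V_0=2^\Z\setminus U$. Given $V_k$, let $w_k$ be the least such positive $w$ above the previous choices, and put $V_{k+1}=V_k\cap T^{-w_k}V_k$. The set $H=\{w_k:k\in\omega\}$ is simple. By induction on the number of terms, a sum $s\in\FS(H)$ with least term $w_k$ satisfies $T^sx\in V_k$. So $s\notin A$.
\end{proof}

Now fix $n$, and let $\tau=T\times T^2\times\cdots\times T^n$. A product $V_1\times\cdots\times V_n$ of clopen subsets of $2^\Z$ is a \emph{good box} if it meets the orbit of a $\tau$-minimal point of $F^n$.

Equivalently, the forward $\tau$-orbit of some point of $F^n$ visits the box with bounded gaps. Indeed, applying a minimal idempotent to such a point produces a minimal point of $F^n$ with the same property. So by compactness, the set of good boxes is simple.

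\begin{lemma}\label{lem:start}
If $K_u\cap U\neq\emptyset$ for every minimal idempotent $u$, then $U^n$ is good.
\end{lemma}

\begin{proof}
Fix a minimal idempotent $p$, and let $u_j$ be its image under multiplication by $j$. Every point of $u_1F\times\cdots\times u_nF\subseteq F^n$ is fixed by $p$ in $(M^n,\tau)$, and so is $\tau$-minimal. Since $K_{u_j}$ meets $U$, the set of $a$ for which $T^{ja}(u_jF)$ meets $U$ belongs to $p$. An $a$ lying in all $n$ of these sets shows that $U^n$ is good.
\end{proof}

\begin{lemma}\label{lem:step}
If $V_1\times\cdots\times V_n$ is good, then there are arbitrarily large $w$ such that $T^wx\in V_1$ and
\[
(V_1\cap T^{-w}V_2)\times\cdots\times(V_{n-1}\cap T^{-w}V_n)\times V_n
\]
is good.
\end{lemma}

\begin{proof}
Let $\vec y=(y_1,\ldots,y_n)\in F^n$ be a minimal point witnessing goodness, and put $\vec y\,'=(x,y_1,\ldots,y_{n-1})$. Let $S=\tau\times\tau$, and consider the $S$-minimal set $Y=I(\vec y,\vec y\,')$. By Lemma \ref{lem:fiber}, an idempotent of $I$ sends $(\vec y,\vec y\,')$ into $F^{2n}$. Hence $Y\subseteq M^{2n}$, and every $(\vec z,\vec z\,')\in Y$ satisfies $z_j\sim z'_j$ for all $j$.

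Define open subsets of $Y$ by
\[
O_0=\{(\vec z,\vec z\,'):\vec z\in V_1\times\cdots\times V_n\},\qquad
O_{n!/j}=\{(\vec z,\vec z\,'):z'_j\in V_j\}\quad(1\leq j\leq n),
\]
and let $O_i=Y$ for the remaining $i\leq n!$. The set $O_0$ is non-empty, because $Y$ projects onto the orbit closure of $\vec y$. Apply Lemma \ref{lem:lift} to the map $(\vec z,\vec z\,')\mapsto z'_j$, with $z_j$ as the target point. It gives $\pi_Y(O_0)\subseteq\pi_Y(O_{n!/j})$.

By Lemma \ref{lem:ap}, there is a $b\in\Z$ for which $\bigcap_iS^{-ib}O_i$ is non-empty. Each point of $Y$ is a limit of points $S^a(\vec y,\vec y\,')$ with $a\to\infty$. So for arbitrarily large $a$,
\[
T^{ja}y_j\in V_j\quad\text{and}\quad T^{ja+n!b}y'_j\in V_j\qquad(1\leq j\leq n).
\]
Put $w=a+n!b$. For $j=1$, the second condition says that $T^wx\in V_1$. For $j>1$, it says that $T^w(T^{(j-1)a}y_{j-1})\in V_j$. Thus $\tau^a\vec y$ lies in the new box, which is therefore good.
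\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By Lemmas \ref{lem:avoid} and \ref{lem:start}, we may assume that $U^n$ is good. Starting from it, apply Lemma \ref{lem:step} repeatedly, each time taking the least suitable positive $w$ above the previous choices. This gives a simple sequence $w_0<w_1<\cdots$ and decreasing boxes $V^k_1\times\cdots\times V^k_n\subseteq U^n$ such that
\[
T^{w_k}x\in V^k_1,\qquad T^{w_k}V^{k+1}_j\subseteq V^k_{j+1}\quad(1\leq j<n).
\]
By induction on $j\leq n$, if $s$ is a sum of $j$ distinct terms of which the least is $w_k$, then $T^sx\in V^k_j\subseteq U$. So $H=\{w_k:k\in\omega\}$ satisfies $\FS^{\leq n}(H)\subseteq A$.
\end{proof}

\end{document}
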